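# The all-or-none law for the FitzHugh–Nagumo equation: ignition, annihilation and transmission of pulses

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the long-time behaviour of the cubic FitzHugh–Nagumo system after a localized stimulus, for a small but fixed recovery rate ε. If the stimulus is subthreshold for the scalar Nagumo equation, the solution returns to rest. If it is superthreshold, the solution converges uniformly to exactly two diverging fast pulses. The result is uniform in the number and position of the stimuli, so it includes the annihilation of colliding pulses. It also holds on every nonuniform axon that transmits scalar fronts in both directions, and there pulses are transmitted without reflection.

## 1. Introduction

We study

$$
v_t=\mathcal Lv+f(v)-w,\qquad w_t=\varepsilon(v-\gamma w),\qquad \mathcal Lv=\rho^{-1}(\rho v_x)_x,\qquad x\in\mathbb R, \tag{1}
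$$

where $f(v)=v(1-v)(v-\alpha)$ and

$$
0<\alpha<\tfrac12,\qquad 0<\gamma<4/(1-\alpha)^2. \tag{2}
$$

The second condition says that $v>\gamma f(v)$ for all $v>0$, so the rest state is the only constant equilibrium.

The coefficient $\rho$ is piecewise $C^1$, bounded between positive constants, and constant on each half-line $\pm x\ge R_0$. The flux $\rho v_x$ is continuous at jumps of $\rho$. The substitution $dy=\sqrt{a/b}\,dx$ turns the operator $a^{-1}\partial_x(b\,\partial_x)$ of [CP] into $\mathcal L$, with $\rho=\sqrt{ab}$. For an axon of radius $r(x)$ this gives $\rho=r^{3/2}$.

### 1.1 Previous results

The model was built to reproduce the all-or-none behaviour of nerve [NAY]. A weak stimulus dies out, a strong one produces pulses whose shape does not depend on the stimulus, and colliding pulses destroy each other. Proving such statements is a classical problem; see the survey [Ha1]. The best results we know are the following.

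- **The pulse and its neighbourhood.** The fast pulse exists for small ε [Ca, Ha2] and is locally unique [La, JKL]. It is stable under small perturbations [Jo, Ya]; see also [AK, CRS]. Well-separated pairs are understood when they move apart [Wr] and before they collide [SW]. Near-pulse solutions persist on cylinders of nearly constant radius [TBS].
- **Thresholds.** Small data decay [RS]. Threshold theorems are known for piecewise linear caricatures [Te, MM]. For the scalar equation, large data converge to diverging fronts [FM], and the threshold is sharp [Zl, DM].
- **Singular limits.** Convergence to interface motion is known on bounded intervals of rescaled time [Ch, SS, AHM]. Global dynamics, including annihilation, is known for a limiting free boundary problem [CNW].
- **Blocking.** Barriers give sufficient conditions for propagation failure at strong heterogeneities [Pa2, CP]. Courdurier and Paduro [CP] ask about the gap between these conditions and the actual transition.

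To our knowledge, convergence to pulses from a stimulus, annihilation, and transmission of a pulse through a heterogeneity of finite strength have not been proved for (1). We prove all three.

### 1.2 Notation

For constant $w$, consider the scalar equation

$$
u_t=\mathcal Lu+f(u)-w. \tag{$N_w$}
$$

Let $v_-<v_+$ be the critical points of $f$, so that $0<v_-<\alpha<\frac12<v_+$. Put $w_+=f(v_+)$. For $f(v_-)\le w\le w_+$, let $h_-(w)\le h_0(w)\le h_+(w)$ be the roots of $f=w$. When $\rho$ is constant, $h_-$ invades $h_+$ by a front of speed

$$c(w)=(3h_0(w)-1-\alpha)/\sqrt2,$$

which is strictly increasing in $w$.

Put $v_*=\frac23(1+\alpha)$ and $w_*=f(v_*)\in(0,w_+)$. Since $f(v_*-u)=w_*-f(u)$, the **mirror map** $u\mapsto v_*-u$ exchanges $(N_0)$ and $(N_{w_*})$. It also exchanges $v_-$ and $v_+$. In particular

$$c(w_*)=-c(0)=c_0:=(1-2\alpha)/\sqrt2.$$

The front of $(N_0)$ is $\phi(x-c_0t)$, where $\phi(\xi)=(1+e^{\xi/\sqrt2})^{-1}$.

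A **fast pulse** is a solution $\Phi_\varepsilon(x-c_\varepsilon t)$ of (1) with constant $\rho$ and $\Phi_\varepsilon(\pm\infty)=0$, with the following behaviour as $\varepsilon\to0$. Its speed tends to $c_0$. Its orbit tends to the loop, traversed once, formed by the front $\phi$, the branch $v=h_+(w)$ for $0\le w\le w_*$, the back $v_*-\phi$, and the branch $v=h_-(w)$. For small ε it is unique up to translation [La, JKL]. We use this uniqueness only to identify the limits that our proof constructs.

### 1.3 Results

Call $\rho$ **conducting** if $U\equiv1$ is the only steady state of $(N_0)$ with $0\le U\le1$ that tends to $1$ at $+\infty$ or at $-\infty$. This says that scalar fronts are blocked in neither direction. A constant $\rho$ is conducting, by the first integral of $U''+f(U)=0$.

A **stimulus** is a bounded function $v_0\ge0$ with nonempty compact support $K$. We solve (1) with data $(v_0,0)$, and write $u^{v_0}$ for the solution of $(N_0)$ with datum $v_0$. A uniformly bounded family $\mathcal V$ of stimuli is called

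- **subthreshold** if $u^{v_0}(x,t)\to0$ as $t\to\infty$, uniformly in $x$ and in $v_0\in\mathcal V$;
- **superthreshold** if, for each $R$, $u^{v_0}(x,t)\to1$ as $t\to\infty$, uniformly for $v_0\in\mathcal V$ and $\operatorname{dist}(x,K)\le R$.

For a single stimulus, superthreshold just means that $u^{v_0}\to1$ locally uniformly.

**Theorem.** *Assume (2). In each case below there is $\varepsilon_0>0$ such that the conclusion holds for all $0<\varepsilon<\varepsilon_0$ and all $v_0\in\mathcal V$.*

*(a) If $\mathcal V$ is subthreshold, then $(v,w)\to0$ uniformly as $t\to\infty$.*

*(b) If $\rho$ is conducting and $\mathcal V$ is superthreshold, there are $x_\pm\in\mathbb R$ such that*

$$
\lim_{t\to\infty}\ \sup_{x\in\mathbb R}\big|(v,w)(x,t)-\Phi_\varepsilon(x-x_+-c_\varepsilon t)-\Phi_\varepsilon(x_--x-c_\varepsilon t)\big|=0.
$$

*Moreover, every point fires exactly once. More precisely, there are a constant $C$, independent of ε and $v_0$, and $C$-Lipschitz functions $T,S$ with $S-T\ge1/(C\varepsilon)$, such that*

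- *$v>\frac12$ for $T(x)+C\le t\le S(x)$;*
- *$v<\alpha$ for $0<t<T(x)$ and for $t\ge S(x)+C$.*

Part (a) is elementary. The main result is (b).

**Corollary 1 (threshold and annihilation).** *Let $\rho$ be constant. There is $\lambda_*>0$ such that, for each $\delta>0$ and all sufficiently small ε:*

- *if $v_0=\mathbf 1_{[0,\lambda]}$ with $\lambda\le\lambda_*-\delta$, the solution returns to rest;*
- *if $v_0$ is the indicator of any finite union of intervals of lengths at least $\lambda_*+\delta$, the solution converges to exactly two diverging fast pulses.*

To see the annihilation, fix ε and take two intervals far apart. By the theorem for one interval and continuous dependence, the solution first comes as close as we wish to four fast pulses. The inner two then collide, and only the outer two survive.

**Corollary 2 (abrupt widening).** *Let $\rho=1$ for $x<0$ and $\rho=\sigma\ge1$ for $x>0$. Put*

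$$\sigma_*^2=\frac{(1-\alpha)^3(1+\alpha)}{\alpha^3(2-\alpha)}.$$

*If $\sigma<\sigma_*$, part (b) applies. The pulse crosses the junction with a delay bounded independently of ε, regains its shape, and is not reflected.*

*If $\sigma>\sigma_*$, there are $\ell,\kappa>0$, independent of ε, such that a stimulus of given amplitude supported in $x\le-\ell$ gives $v\le\alpha$ on $x\ge0$ for $t\le\kappa/\varepsilon$.*

Thus the scalar critical ratio of [Pa1] is exactly the threshold for conduction with bounded delay in the full system. In case (iii) of [CP] we have $\sigma=(1+p)^{3/2}$. For their parameters $\alpha=0.3$, $\gamma=5$, and small ε, we obtain transmission for every $p<\sigma_*^{2/3}-1\approx1.13$.

We do not prove that the block for $\sigma>\sigma_*$ is permanent. Nor do we treat stimuli that approach the threshold as $\varepsilon\to0$; simulations indicate that near-threshold dynamics in excitable media can be much more complicated [CL]. The number $\varepsilon_0$ is not explicit.

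### 1.4 Method

Solutions of (1) are not ordered by their data, and estimates of Gronwall type lose control after times of order $1/\varepsilon$. We instead define the firing and recovery times as Lipschitz envelopes of hitting times. Where an envelope is attained, the solution is close to an entire solution of $(N_w)$ that is controlled in a backward cone. A Liouville theorem for such solutions (§2) then describes $(v,w)$ for all time, with an error $o(1)$ (§§3–4).

This error is not known to lie within the ε-dependent basin of the local stability theorems. In §5 we therefore prove directly that $(v,w)_x+k(t)(v,w)_t$ decays exponentially for a suitable $k(t)$.

## 2. The scalar equation

Let $\mathcal R$ consist of the translates of $\rho$ and its two constant limits. This set is compact in $L^1_{\rm loc}$. In this section $\rho$ is conducting, $(N_w)$ may have any coefficient in $\mathcal R$, $0\le w\le w_+$, and all solutions are bounded.

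By Nash's Hölder estimate, bounded sequences of solutions have subsequences that converge locally uniformly to a solution of the limiting equation. Comparison with spatially constant solutions gives:

**(E)** A solution defined for all $t\le t_0$ satisfies $h_-\le u\le h_+$. If $u\le v_-$ everywhere, then $u\equiv h_-$. If $u\ge v_+$ everywhere, then $u\equiv h_+$.

We say that $u$ **collapses** if $u\to h_-(w)$ locally uniformly as $t\to\infty$. The mirror map turns statements about collapse at $w=w_*$ into statements about solutions of $(N_0)$ that tend to $1$.

Let $F_w(u)=\int_0^u(f-w)$. If $c(w)>0$, then $F_w(h_-)>F_w(h_+)$, and we define $\beta\in(h_-,h_0]$ by $F_w(\beta)=F_w(h_+)$. We use two standard constructions from the phase plane of

$$\psi''+c\psi'+f(\psi)-w=0; \tag{3}$$

see [AW, FM].

**Bumps.** Suppose that $c=0<c(w)$ and $h_-<m<\beta$. Alternatively, suppose that $0<c<c(w)$, $w<w_+$, and $m>h_-$ is close to $h_-$. The solution of (3) with $\psi(0)=m$, $\psi'(0)=0$ rises monotonically to $h_+$ in finite length on both sides. Extend it by $h_+$ and call it $B$. Then $B(x-x_0-ct)$ is a supersolution as long as $\rho$ is constant where $B<h_+$.

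**Ramps.** Let $w<w_+$ and $c>0$. Follow backward the orbit of (3) that increases to the saddle $h_+$.

- If $c>c(w)$, it reaches the level $\theta=h_-$ with positive slope.
- If $c(w)>0$, it reaches some level $\theta<\beta$ with positive slope, however small $c$ is. Indeed $\frac12\psi'^2+F_w(\psi)>F_w(h_+)$ along it.

In both cases, by continuity, for small $\delta>0$ there is an increasing solution with $\psi(0)=\theta$, $\psi(\xi_1)=h_+-\delta>v_+$ and $\psi'(\xi_1)=0$. We extend it by $h_+-\delta$ for $\xi>\xi_1$.

**Lemma 1.** *(a) There are $w_1<w_*$ with $c(w_1)>0$, and $\eta,L>0$, with the following property. If $w\in[w_1,w_+]$, $u\le h_+(w)$, and $u(\cdot,0)\le h_-(w)+\eta$ on $[-L,L]$, then $u$ collapses. The convergence is uniform over $w$, over $\mathcal R$, and over uniformly bounded $u$.*

*(b) If $u\le h_+(w)$ collapses and $0<c<c(w)$, then $u(\pm ct,t)\le0$ for all large $t$.*

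*Proof.* (a) Place a stationary bump with parameters $(w,m)$ where $\rho$ is constant. The solution starting from it decreases to a steady state $U$. We claim that $U\equiv h_-(w)$ whenever $(w,m)$ is close enough to $(w_*,h_-(w_*))$.

Otherwise there are steady states $U_k\not\equiv h_-$ whose parameters tend to this point. They satisfy $U_k\le v_-$ on intervals of length tending to infinity, because the bumps do. By (E), the maximal such interval has a finite endpoint. Centre there and pass to the limit. We get a steady state $U$ of $(N_{w_*})$ with $U(0)=v_-$ and $U\le v_-$ on a half-line. By (E) applied to translates, $U\to h_-(w_*)$ along that half-line. Then $v_*-U$ contradicts the conducting hypothesis.

Fix such a pair $(w_1,m)$ with $w_1<w_*$ and $m<0$, and put $\eta=m-h_-(w_1)$. Take $L$ so large that, for every coefficient in $\mathcal R$, the bump can be placed inside $[-L,L]$.

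A solution $u$ as in the statement is a subsolution of $(N_{w_1})$ and starts below the bump. The solutions starting from the bumps form a compact family and decrease to $h_-(w_1)$. By Dini's theorem they do so uniformly on compact sets. Hence every limit of a sequence $u_k(\cdot,t_k+\cdot)$ with $t_k\to\infty$ is an entire solution below $v_-$. By (E) it equals $h_-$.

(b) Choose $w'\le w$ with $w'<w_+$, and $c'$ with $c<c'<c(w')$. Take a bump of speed $c'$ for $(N_{w'})$ with minimum $m<0$. Centre it at a point $x_0$ far to the right of the heterogeneity. It lies above $u(\cdot,t')$ for all large $t'$. So $u(x_0+c'(t-t'),t)\le m$ whenever $t\ge t'$ and $t'$ is large. This covers the points $(ct,t)$ with $t$ large. The left side is the same. ∎

A *backward cone of speed $c$* is a set $\{|x-x_0|<c(t_0-t)\}$.

**Lemma 2.** *Let $u$ be an entire solution of $(N_w)$.*

*(a) If $w<w_+$ and $u\ge v_+$ in a backward cone of speed $c>\max(c(w),0)$, then $u\equiv h_+$.*

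*(b) If $w_1\le w<w_+$ and $u\ge v_+$ in a backward cone of any speed $c>0$, then $u\equiv h_+$ or $u$ collapses.*

*(c) If $w=w_+$, then $u\equiv v_+$ or $u$ collapses.*

*Proof.* For (a) and (b), put the vertex at the origin and choose $0<c''<c'<c$. In case (a), also require $c''>c(w)$. By (E) applied to translates, $u\to h_+$ uniformly on $|x|\le c'|t|$ as $t\to-\infty$.

Let $\psi$ be a ramp of speed $c''$, with $\theta=h_-$ in case (a) and $\theta<\beta$ in case (b). Suppose that

$$u(x,t)\ge\theta\quad\text{for all }t\text{ and all sufficiently large }|x|. \tag{4}$$

Fix $t_2$, let $t_1$ be very negative, and put $\lambda(t)=c'|t_1|-c''(t-t_1)$. On $[t_1,t_2]$, $\lambda$ is as large as we like. So $\psi(\lambda(t)-|x|)$ is constant near the origin and near the heterogeneity. It is therefore a subsolution on $|x|\le\lambda(t)$, and it lies below $u$ on the parabolic boundary. Letting $t_1\to-\infty$ gives $u\ge h_+-\delta$ everywhere, and (E) gives $u\equiv h_+$. This proves (a), where (4) is automatic.

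In case (b) we may now assume that (4) fails. Then

$$m:=\liminf_{|x|\to\infty}\ \inf_t u(x,t)<\beta.$$

A limit of translates of $u$ is an entire solution $\tilde u$, with constant coefficient, such that $m=\tilde u(0,0)\le\tilde u\le h_+$.

We show that $m=h_-$, using Modica's gradient estimate [Mo]. Note that $F_w\le F_w(m)$ on $[m,h_+]$. Where $\tilde u_x\ne0$, the function $P=\frac12\tilde u_x^2+F_w(\tilde u)$ satisfies

$$P_t-P_{xx}=\frac{f(\tilde u)-w-\tilde u_{xx}}{\tilde u_x}\,P_x.$$

Suppose that $\sup P>F_w(m)$, and pass to a further limit of translates for which the supremum is attained. At every maximum point $\tilde u_x\neq0$. By the strong maximum principle, $P$ is constant on that whole time slice. Then $|\tilde u_x|$ is bounded below on $\mathbb R$, which is impossible.

Hence $\tilde u_x^2\le2(F_w(m)-F_w(\tilde u))$. If $m>h_-$, integrating this inequality shows that $\tilde u(\cdot,0)$ lies below the stationary bump with minimum $m$. The bump is a supersolution and not a solution, so $\tilde u(0,t)<m$ for $t>0$. This is a contradiction.

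So $m=h_-$, and $\tilde u(\cdot,0)\equiv h_-$ by the strong maximum principle. A translate of $u$ therefore satisfies the hypothesis of Lemma 1(a), and $u$ collapses.

(c) This is a hair-trigger effect as in [AW]. The function $d=v_+-u\ge0$ satisfies $d_t\ge\mathcal Ld$. If $d\not\equiv0$, the Gaussian lower bound for the heat kernel [Ar] gives $d\ge\kappa t^{-1/2}$ on $|x|\le\sqrt t$ for large $t$.

The zero of $f-w_+$ at $v_+$ is quadratic, so the stationary bump of depth $\kappa t^{-1/2}$ has width $O(t^{1/4})$. For large $t$ it can be placed above $u(\cdot,t)$, away from the heterogeneity. The solution starting from it decreases to a bounded steady state $U$ with $(\rho U')'=\rho\,(w_+-f(U))\ge0$. Such a $U$ is constant, so it equals $h_-$. ∎

## 3. Every point fires exactly once

It suffices to take arbitrary sequences $\varepsilon_n\to0$ and $v_{0,n}\in\mathcal V$, and to prove the conclusions for large $n$. We usually omit the index $n$, and we pass to subsequences without comment. Constants $C,\kappa>0$ do not depend on $n$.

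For large $M$, the rectangle $|v|\le M$, $|w|\le M/\gamma$ contains the data and is invariant [RS]. So the solution is global and $|w_t|\le C\varepsilon$. The functions $v$ are equicontinuous away from $t=0$. The formula $w=\varepsilon\int_0^te^{-\varepsilon\gamma(t-s)}v\,ds$ shows that the functions $w$ are equicontinuous.

A **local limit** at $(x_n,t_n)$ is a locally uniform subsequential limit $u$ of $v(x_n+\cdot,t_n+\cdot)$. It solves $u_t=\mathcal Lu+f(u)-\bar w(x)$, with coefficient in $\mathcal R$, where $\bar w$ is the limit of $w(x_n+\cdot,t_n)$. It is entire if $t_n\to\infty$.

The next lemma will show that $\bar w$ is constant. Let $W$ solve

$$W'=h_+(W)-\gamma W,\qquad W(0)=0.$$

By (2), $W$ increases and reaches $w_*$ and $w_+$ at finite times $D_*<D_+$.

**Lemma 3.** *Let $A_1\ge 0$ and $A_2$ be Lipschitz, uniformly in $n$, with $A_2\equiv\infty$ allowed. Put $\Omega=\{A_1(x)<t<A_2(x)\}$. Let $A_1(x_n)\le t_n\le A_2(x_n)$ and $s_n=\varepsilon(t_n-A_1(x_n))$. In (a) and (b), assume that $w(x_n+\cdot,A_1(x_n))$ tends locally uniformly to a constant $\bar w\in[0,w_+]$.*

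*(a) If $v\le v_-$ in $\Omega$, then $w(x_n+\cdot,t_n)-\hat w(s_n)\to0$ locally uniformly. Here $\hat w\in[0,\bar w]$ solves $\hat w'=h_-(\hat w)-\gamma\hat w$, $\hat w(0)=\bar w$.*

*(b) If $v\ge v_+$ in $\Omega$, $\bar w=0$ and $s_n\to s\le D_+$, then $w(x_n+\cdot,t_n)\to W(s)$ locally uniformly.*

*(c) Fix a large $n$ and suppose that $v\le v_-$ in $\Omega$. If $A_2\equiv\infty$, then $(v,w)\to0$ uniformly as $t-A_1(x)\to\infty$. If $A_1\equiv0$ and $A_2\le C\operatorname{dist}(\cdot,K)$, then $(v,w)\to0$ uniformly as $A_2(x)-t\to\infty$ with $t\ge1$.*

*Proof.* In (a), put $\hat v=h_-(\hat w)$. In (b), first assume $s<D_+$, and put $\hat w=W$, $\hat v=h_+(W)$. Evaluate these functions at $\varepsilon(t-A_1(x_n))$, and set $p=v-\hat v$, $q=w-\hat w$. Then

$$p_t=\mathcal Lp+f(v)-f(\hat v)-q+O(\varepsilon),\qquad q_t=\varepsilon(p-\gamma q).$$

In $\Omega$, the values $v$ and $\hat v$ lie on the same decreasing branch of $f$, and $\hat v$ stays away from its endpoint. So $p\,(f(v)-f(\hat v))\le-\kappa p^2$ there. For small fixed $\mu>0$, let

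$$E(t)=\int\rho\,e^{-\mu|x-x_n|}(\varepsilon p^2+q^2)\,dx.$$

The terms $pq$ cancel in $E'$. Diffusion contributes at most $\frac12\varepsilon\mu^2\int\rho e^{-\mu|x-x_n|}p^2$, which is absorbed. At time $t$, a point outside $\Omega$ is at distance at least $\kappa\min(t-A_1(x_n),A_2(x_n)-t)$ from $x_n$. Hence

$$E'\le-2\gamma\varepsilon E+C\varepsilon^2+C\varepsilon\big(e^{-\kappa(t-A_1(x_n))}+e^{-\kappa(A_2(x_n)-t)}\big). \tag{5}$$

It follows that $E(t_n)\le E(A_1(x_n))+C\varepsilon\to0$. Equicontinuity gives locally uniform convergence. The case $s=D_+$ follows from the case $s<D_+$ and the bound $|w_t|\le C\varepsilon$.

For (c), take $\hat v=\hat w=0$ and an arbitrary centre $x_n$. The term $C\varepsilon^2$ is then absent from (5), which gives the first claim. For the second claim, the first exponential is also absent, and $E(0)\le Ce^{-\kappa A_2(x_n)}$. Thus $E(t)\le Ce^{-\kappa(A_2(x_n)-t)}$. ∎

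On bounded time intervals, $v-u^{v_0}=O(\varepsilon)$ uniformly. On such intervals we also have $u^{v_0}\to0$ uniformly as $\operatorname{dist}(x,K)\to\infty$, by the Gaussian upper bound [Ar].

Put $b=2+\max(K\cup\{R_0\})$. Comparison with a cooperative linear system gives

$$|v|,|w|\le Me^{\Lambda t-(x-b)}\qquad(x\ge b) \tag{6}$$

for a large constant $\Lambda$. The same bound holds on the left, and with any other exponential rate if $\Lambda$ is increased.

**Proof of part (a) of the Theorem.** Choose $t_0$ such that $u^{v_0}\le v_-/2$ for $t\ge t_0$. Suppose that $v(x_n,t_n)\ge v_-$ at a first time $t_n\ge t_0$. Then $t_n\to\infty$. By Lemma 3(a), the local limit solves $(N_0)$. It satisfies $u\le v_-=u(0,0)$ for $t\le0$, which contradicts (E). So $v<v_-$ for $t\ge t_0$, and Lemma 3(c) applies. Neither (E) nor Lemma 3 uses the conducting hypothesis. ∎

From now on we assume the hypotheses of part (b). Fix speeds

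$$0<c_1<c(w_1)<c_2<c_0.$$

The **envelope of speed $c$** of a closed set $\mathcal A\subset\mathbb R\times[0,\infty)$ is

$$\Theta(x)=\min\{t'+|x-x'|/c:\ (x',t')\in\mathcal A\}.$$

It is $1/c$-Lipschitz, or identically $\infty$ if $\mathcal A$ is empty. We call a minimizer $(x',t')$ a **source** of $x$. Then $\Theta(x')=t'$, and the backward cone of speed $c$ at the source misses $\mathcal A$. Minimality also gives:

**(M)** If $\mathcal A$ contains both points $(x'\pm R,t'+s)$, where $s<R/c$, then $|x-x'|<R$.

### Step 1. The firing time

Let $T$ be the envelope of speed $c_2$ of the closed set $\{t>0,\ v\ge v_-\}\cup(K\times\{0\})$. Then $v<v_-$ for $0<t<T(x)$. By (6),

$$T(x)\ge(x-b-C)/\Lambda, \tag{7}$$

and similarly on the left. By Lemma 3(a), every local limit on the graph of $T$ solves $(N_0)$.

*Claim: every such local limit is nonnegative and tends to $1$ locally uniformly.*

Given $x_n$, let $u$ be a local limit at its source $(x_n',t_n')$.

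- If $t_n'\to\infty$, then $u$ is entire, $u\le v_-$ in a backward cone, and $u(0,0)\ge v_-$. The mirror image of Lemma 2(b) gives $u\to1$.
- If $t_n'$ is bounded, so is $\operatorname{dist}(x_n',K)$. Then $u$ is a limit of translates of the functions $u^{v_0}$, and $u\to1$ because $\mathcal V$ is superthreshold.

In both cases $u\ge0$. Since $c_2<c_0$, the mirror image of Lemma 1(b) gives $R$ and $s<R/c_2$ with $u(\pm R,s)>v_-$. By (M), $x_n-x_n'$ is bounded. So the local limit at $(x_n,T(x_n))$ is a translate of $u$, and the claim follows.

The claim holds uniformly. Indeed, there is $\tau$ such that, for all large $n$ and all $x$, we have $v(\cdot,T(x)+s)\ge1-\eta$ on $[x-L,x+L]$ for some $s\in[1,\tau]$. Otherwise a sequence of counterexamples with $\tau\to\infty$ would contradict the claim. Lemma 1(a) now gives $\tau_0$ such that

$$u(0,t)\ge v_*>v_+\quad\text{for }t\ge\tau_0,\ \text{for every local limit on the graph of }T. \tag{8}$$

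### Step 2. The recovery time

By (2), we can fix $v_1$ with $\max(\frac12,\gamma w_+)<v_1<v_+$. Let $S_0$ and $S$ be the envelopes of speed $c_1$ of

$$\{t\ge T(x)+\tau_0,\ v\le v_+\}\qquad\text{and}\qquad\{t\ge T(x)+\tau_0,\ v\le v_1\},$$

respectively. Since $c_1<c_2$, we have $T+\tau_0\le S_0\le S$. For the same reason, passing from a point to its source does not increase $S_0-T$.

**(i) The plateau.** Suppose that $T(x_n)\le t_n\le S_0(x_n)$ and $\varepsilon(t_n-T(x_n))\to s\le D_+$. By Lemma 3(b), $w(x_n+\cdot,t_n)\to W(s)$.

**(ii) Upper bound.** *If $\liminf\varepsilon(S_0-T)(x_n)\ge D_+$, then $\varepsilon(S-T)(x_n)\to D_+$.*

By (i), $w\to w_+$ near $x_n$ at time $T(x_n)+D_+/\varepsilon$. Suppose that $\varepsilon(S-T)(x_n)\ge D_++2\delta$ for some $\delta>0$. Until time $S$ we have $w_t\ge\varepsilon(v_1-\gamma w)$, and $v_1>\gamma w_+$. So the local limit at time $T(x_n)+(D_++\delta)/\varepsilon$ has $u\ge v_1$ and $\bar w\ge w_++\kappa$. Then $u_t\le\mathcal Lu-\kappa$, which is impossible for a bounded entire function.

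In particular, $S_0$ is finite and $\varepsilon(S_0-T)\le D_++o(1)$ uniformly.

**(iii) Lower bound.** *Every limit point $D$ of $\varepsilon\inf(S_0-T)$ satisfies $W(D)>w_1$.*

Choose $x_n$ with $(S_0-T)(x_n)\le\inf(S_0-T)+1$. Replacing $x_n$ by its source, we may assume that $v(x_n,S_0(x_n))\le v_+$. By (8), $(S_0-T)(x_n)\to\infty$. Moreover,

$$S_0(x)\ge T(x)+\inf(S_0-T)\ge S_0(x_n)-1-|x-x_n|/c_2.$$

So the local limit at $(x_n,S_0(x_n))$ is an entire solution of $(N_{W(D)})$. It satisfies $u(0,0)\le v_+$, and $u\ge v_+$ in a backward cone of speed $c_2>c(w_1)$. If $W(D)\le w_1$, this contradicts Lemma 2(a).

**(iv) Recovery before the fold.** *If $\varepsilon(S_0-T)(x_n)\to D<D_+$, then the local limit at $(x_n,S_0(x_n))$ collapses, and $(S-S_0)(x_n)$ is bounded.*

By (i) and (iii), the local limit $u$ at the source of $x_n$ solves $(N_w)$ with $w_1<w<w_+$. It satisfies $u\ge v_+$ in a backward cone, and $u(0,0)\le v_+<h_+(w)$. By Lemma 2(b), it collapses. Since $c(w)>c_1$, Lemma 1(b) and (M) show that the source is at bounded distance from $x_n$. Both assertions follow.

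**(v) Recovery in general.** By (ii) and (iv), $\varepsilon(S-S_0)\to0$ uniformly. So every local limit at $(x_n,S(x_n))$ solves $(N_w)$, where

$$w=W(D)\in(w_1,w_+],\qquad D=\lim\varepsilon(S-T)(x_n).$$

*Every such local limit collapses.* Consider first the local limit at the source of $x_n$ for $S$. If $D<D_+$ there, it collapses by (iv). If $D=D_+$ there, it collapses by Lemma 2(c), because $u(0,0)\le v_1<v_+$. As before, Lemma 1(b) and (M) show that the source is at bounded distance from $x_n$.

The argument used for (8) now gives $\tau_1$ such that

$$u(0,t)\le0\quad\text{for }t\ge\tau_1,\ \text{for every local limit on the graph of }S. \tag{9}$$

### Step 3. There is no second firing

For large $n$,

$$v<v_-\quad\text{whenever }t\ge S(x)+\tau_1. \tag{10}$$

Suppose not. Since $S(x)\to\infty$ as $|x|\to\infty$, there is an earliest point $(x_n,t_n)$ at which (10) fails. By (9), $t_n-S(x_n)\to\infty$. Apply Lemma 3(a) with $A_1=S+\tau_1$ and $A_2\equiv t_n$. The local limit solves $(N_w)$ for a constant $w\in[0,w_+]$, and $u\le v_-\le u(0,0)$ for $t\le0$. This contradicts (E).

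This proves the last assertion of the Theorem. By Lemma 3(c), for each fixed large $n$ and for $t\ge1$,

$$(v,w)(x,t)\to0\quad\text{uniformly as }T(x)-t\to\infty\ \text{ or }\ t-S(x)\to\infty. \tag{11}$$

## 4. The outgoing wave

We treat the half-line $x\ge b$. The left side is symmetric. We use the following result [Ham, Proposition 2.2].

**(F)** Let $u$ be an entire solution of $(N_w)$, with constant $\rho$ and $w<w_+$. Suppose that, for some function $\xi(t)$, $u$ tends to one of $h_\pm$ as $x-\xi(t)\to+\infty$ and to the other as $x-\xi(t)\to-\infty$, uniformly in $t$. Then $u$ is a travelling front.

### The front

We first show that

$$T(x')-T(x)\ge\kappa(x'-x)-C\qquad(x'\ge x\ge b). \tag{12}$$

Take $\kappa$ with $1/\kappa>\max(\Lambda,c(w_+))$. By (7), $T(y)-\kappa y$ attains its minimum over $y\ge x$ at some point $x''$. It suffices to bound $x''-x$.

Suppose that $x_n''-x_n\to\infty$. The local limit at $(x_n'',T(x_n''))$ is entire and satisfies $u\le v_-$ for $t<\kappa x$. This region contains a backward cone of speed $1/\kappa$. The mirror image of Lemma 2(a) gives $u\equiv0$, contradicting Step 1.

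Now let $x_n-b\to\infty$. Let $u$ be a local limit at $(x_n,T(x_n))$, and let $\bar T$ be the limit of $T(x_n+\cdot)-T(x_n)$. Then $u\le v_-$ for $t\le\bar T(x)$, and $u\ge v_+$ for $t\ge\bar T(x)+\tau_0$. By (12) and (E), the hypothesis of (F) holds, so $u=\phi(x-c_0t-\xi_0)$. The same two inequalities then give

$$|\xi_0|\le C,\qquad |\bar T(x)-x/c_0|\le C. \tag{13}$$

### The duration

Put $G=S-T$. This function is uniformly Lipschitz, and $0\le G\le C/\varepsilon$. We claim that

$$\varepsilon G=D_*+o(1)\quad\text{uniformly for }x\ge b+\varepsilon^{-2}. \tag{14}$$

Suppose that $x_n\ge b+\varepsilon^{-1}$ and $\varepsilon G(x_n)\to D>D_*$. Choose $c$ with $c_0<c<c(W(D))$. By (v) and Lemma 1(b), for each large $R$ we have $S(x_n+R)\le S(x_n)+R/c$ along a subsequence. Together with (13), this gives $G(x_n+R)\le G(x_n)-1$ for some $R\ge1$.

Arguing by contradiction, we obtain a uniform statement. For each $\delta>0$ there is $R_1$ such that, for large $n$,

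$$x\ge b+\varepsilon^{-1},\quad \varepsilon G(x)\ge D_*+\delta\quad\Longrightarrow\quad G(x+R)\le G(x)-1\ \text{ for some }R\in[1,R_1].$$

Move to the right by such steps when $\varepsilon G\ge D_*+\delta$, and by unit steps otherwise. Within $C/\varepsilon$ steps, $\varepsilon G$ falls below $D_*+\delta$. After that it never exceeds $D_*+\delta+CR_1\varepsilon$. Hence $\varepsilon G\le D_*+o(1)$ for $x\ge b+\varepsilon^{-4/3}$.

On this half-line, $S-S_0$ is bounded, by (iv). The proof of (12) applies there to $S_0$, using Lemma 2(a) and (iv). So $S$ also satisfies (12) on this half-line.

Let $x_n\ge b+\varepsilon^{-3/2}$ and $\varepsilon G(x_n)\to D$. By (10), (E) and (F), the local limit at $(x_n,S(x_n))$ is a front moving to the right with speed $c(W(D))>0$. The analogue of (13) holds for $S$ with this speed. If $D<D_*$, the speed is less than $c_0$, so $G(x_n+R)\ge G(x_n)+1$ for some $R\ge1$. The same stepping argument gives the lower bound in (14).

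### The two layers

Translate space and time so that $b=0$ and $T(0)=0$. On $x\ge-2$ the coefficient is constant and the initial data vanish. Interior parabolic estimates and the integral formula for $w$ therefore bound each derivative of $(v,w)$ on $x\ge0$, uniformly in $n$ and $t$. By (6), on bounded time intervals all these derivatives decay faster than any exponential as $x\to\infty$.

For $t\ge\varepsilon^{-3}$, let $X(t)$ be the largest point where $v=\frac12$. Let $Y(t)$ be the smallest $x\ge0$ where $v=v_*-\frac12$. Both levels exceed $v_-$. By (10) and (12)–(14), we have $T(X)=t+O(1)$ and $S(Y)=t+O(1)$. The crossings are transversal, so $X$ and $Y$ are smooth.

The following hold as $n\to\infty$, uniformly in $t\ge\varepsilon^{-3}$.

**(P1)** The local limit at $(X(t),t)$ is $\phi(x-c_0t)$. The local limit at $(Y(t),t)$ is $v_*-\phi(x-c_0t)$, with $\bar w=w_*$. Derivatives converge as well, so $X',Y'=c_0+o(1)$.

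**(P2)** $\kappa/\varepsilon\le X-Y\le C/\varepsilon$, and $Y\ge\kappa t$.

**(P3)** There is $\ell_0$ such that $f'(v)\le-\alpha/2$ at all points $x\ge0$ at distance at least $\ell_0$ from $X$ and $Y$.

Only (P3) needs a further argument. If the distance of $x_n$ from both layers tends to infinity, then so do $|t_n-T(x_n)|$ and $|t_n-S(x_n)|$. By Lemma 3, (14) and (E), the local limit is a constant. It is either $h_-(w)$ with $w\ge0$, or $h_+(w)$ with $w\le w_*$. These values lie outside $(0,v_*)$, so $f'\le-\alpha$ at them.

## 5. Convergence for fixed ε

Write $c=c_0$. In this section $o(1)$ refers to $n\to\infty$, uniformly for $t$ beyond some time that may depend on $n$. The letter $r$ denotes any term that is $O(e^{-\kappa t})$. Put $a=f'(v)$ for $x\ge0$, and $a=-\alpha$ for $x<0$. Since $f'(v_*-\phi)=f'(\phi)$, the same linear operator appears at both layers.

### 5.1 Linear estimates

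Let $\phi^*(\xi)=-e^{c\xi}\phi'(\xi)>0$. It solves $\phi^{*\prime\prime}-c\phi^{*\prime}+f'(\phi)\phi^*=0$ and decays like $e^{-\sqrt2\alpha\xi}$ at $+\infty$.

The operator $-\partial_\xi^2-c\partial_\xi-f'(\phi)$ is self-adjoint in $L^2(e^{c\xi}d\xi)$. Its essential spectrum is strictly positive, and its ground state is $\phi'$, with eigenvalue $0$. Therefore

$$\int e^{c\xi}\big(p'^2-f'(\phi)p^2\big)\ge\kappa\int e^{c\xi}p^2-C\Big(\int p\,\phi^*\Big)^2. \tag{15}$$

For $Z=X,Y$, put $P_Zp=\int p\,\phi^*(x-Z)\,dx$. With $\xi=x-Y(t)$, define

$$\|p\|^2=\int e^{c\xi}p^2,\qquad \|p\|_*^2=\int\min\big(e^{c\xi},e^{c\ell-\mu(\xi-\ell)}\big)\,p^2,\qquad H=e^{c(X-Y)/2}.$$

Here $\mu\in(0,\alpha)$ is small and $\ell$ is large. Both are fixed in the next proof. By (P2), $H\ge e^{\kappa/\varepsilon}$. By Cauchy–Schwarz,

$$|P_Xp|\le CH^{-1}\|p\|,\qquad |P_Yp|\le C\|p\|_*\le C\|p\|.$$

Bounded functions have bounded $\|\cdot\|_*$ norm.

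**Lemma 4.** *Let $p_t=p_{xx}+ap+g$ and $q_t=\varepsilon(p+g_1)$. For a small fixed $\nu>0$, put $Q(p,q)=\|p\|^2+\nu\varepsilon^{-2}\|q\|^2$. Then*

$$\frac{d}{dt}Q\le-\kappa Q+C\big((P_Yp)^2+H^2(P_Xp)^2+\|g\|^2+\|g_1\|^2\big), \tag{16}$$

$$\frac{d}{dt}\|p\|_*^2\le-\kappa\|p\|_*^2+C\big((P_Yp)^2+\varepsilon^2H^{-2}\|p\|^2+\|g\|_*^2\big), \tag{17}$$

$$\frac{d}{dt}P_Xp=P_Xg+o(1)H^{-1}\|p\|,\qquad \frac{d}{dt}P_Yp=P_Yg+o(1)\|p\|_*. \tag{18}$$

*Proof.* Let $\omega$ be either weight. Then

$$\frac12\frac{d}{dt}\int\omega p^2=-\int\omega(p_x^2-ap^2)+\frac12\int(\omega_t+\omega_{xx})p^2+\int\omega pg.$$

Since $Y'=c+o(1)$, we have $\omega_t+\omega_{xx}\le(\mu(\mu+c)+o(1))\,\omega$. The corner of the second weight contributes a negative measure.

Choose cutoffs with $\chi_X^2+\chi_Y^2+\chi_0^2=1$ and derivatives $O(1/\ell)$. Here $\chi_Z=1$ for $|x-Z|\le\ell/2$, and $\chi_Z=0$ for $|x-Z|\ge\ell$. Then

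$$\int\omega(p_x^2-ap^2)\ge\sum_j\int\omega\big((\chi_jp)_x^2-a(\chi_jp)^2\big)-C\ell^{-2}\int\omega p^2.$$

We treat the three pieces as follows.

- For $\chi_0p$, use (P3).
- For $\chi_Yp$, use (P1) and (15). Note that $|P_Y((1-\chi_Y)p)|\le\delta_\ell\|p\|_*$, where $\delta_\ell\to0$ as $\ell\to\infty$.
- For $\chi_Xp$ and the first weight, argue in the same way, using $e^{c\xi}=H^2e^{c(x-X)}$. For the second weight, use only $a\le C$. On the support of $\chi_X$, this weight is at most $Ce^{-\mu(X-Y)}H^{-2}e^{c\xi}\le\varepsilon^2H^{-2}e^{c\xi}$.

Now take $\mu$ small, then $\ell$ large, then $n$ large. This gives (17), and the corresponding estimate for $\|p\|^2$. Also

$$\frac d{dt}\|q\|^2\le-cY'\|q\|^2+2\varepsilon\|q\|\,\|p+g_1\|\le-\kappa\|q\|^2+C\varepsilon^2\big(\|p\|^2+\|g_1\|^2\big).$$

For small $\nu$, this yields (16).

Finally, with $\phi$ and $\phi^*$ evaluated at $x-Z$,

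$$\frac d{dt}P_Zp=P_Zg+\int p\,\big[(a-f'(\phi))\phi^*+(c-Z')\phi^{*\prime}\big].$$

So (18) follows from (P1), Cauchy–Schwarz and dominated convergence. ∎

### 5.2 Removing the translation of the front

Let $\chi(x)$ be smooth, equal to $0$ for $x\le0$ and to $1$ for $x\ge1$. Both $(z,\zeta)=\chi\,(v_t,w_t)$ and $\chi\,(v_x,w_x)$ solve the linearized system

$$p_t=p_{xx}+ap-q+e,\qquad q_t=\varepsilon(p-\gamma q).$$

Here and below, $e$ denotes a bounded function supported in $[0,1]$. By (P2), $\|e\|=r$.

We have $|z|\le C$ and $|\zeta|\le C\varepsilon$. By (16), $Q(z,\zeta)'\le-\kappa Q(z,\zeta)+CH^2$. Since $H'=o(1)H$, for large $t$ we get

$$\|z\|+\varepsilon^{-1}\|\zeta\|\le CH. \tag{19}$$

Let $I=\int e^{c\xi}\phi'^2$. By (P1),

$$P_Xz=cI+o(1),\qquad P_Yz=-cI+o(1),\qquad P_X(\chi v_x)=-I+o(1).$$

We can therefore define $k(t)=1/c+o(1)$ by

$$(p,q)=\chi\,(v_x,w_x)+k\,(z,\zeta),\qquad P_Xp=0.$$

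Then

$$p_t=p_{xx}+ap-q+k'z+e,\qquad q_t=\varepsilon(p-\gamma q)+k'\zeta.$$

Our goal is to show that $N=\|p\|+\varepsilon^{-1}\|q\|$ decays exponentially. Differentiating $P_Xp=0$ and using (18) gives

$$H|k'|\le o(1)N+r. \tag{20}$$

### 5.3 The displacement of the back

Put $m=P_Yp/P_Yz$. This function is bounded, and $|m|\le CN$. We subtract the corresponding mode in two ways.

**First decomposition.** Let $(\tilde p,\tilde q)=(p,q)-m(z,\zeta)$. Then $P_Y\tilde p=0$ and

$$\tilde p_t=\tilde p_{xx}+a\tilde p-\tilde q+(k'-m')z+e.$$

We have $\|\tilde q\|_*\le C\varepsilon N$. By (19), also $\|\tilde p\|_*+H^{-1}\|\tilde p\|\le CN$. So (18) and then (17) give

$$(m'-k')P_Yz=-P_Y\tilde q+o(1)\|\tilde p\|_*+r, \tag{21}$$

$$\frac d{dt}\|\tilde p\|_*^2\le-\kappa\|\tilde p\|_*^2+C\varepsilon^2N^2+r. \tag{22}$$

In particular, $|m'|\le o(1)N+r$.

**Second decomposition.** With $\phi=\phi(x-Y)$, let

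$$\hat p=p-cm\phi',\qquad \hat q=q+\varepsilon m\phi,\qquad \hat Q=Q(\hat p,\hat q).$$

The norms $\|\phi\|$, $\|\phi'\|$ and $\|\phi''\|$ are finite. Hence $N^2\le C(\hat Q+m^2)$. The pair $(\hat p,\hat q)$ satisfies the equations of Lemma 4 with

$$g=-q+k'z+e-cm'\phi'+cm\big[(Y'-c)\phi''+(a-f'(\phi))\phi'\big],$$

$$g_1=-\gamma q+\varepsilon^{-1}k'\zeta+m'\phi+m(c-Y')\phi'.$$

By (19), (20), (P1) and dominated convergence, $\|g\|+\|g_1\|\le o(1)N+r$. Next, $P_Y\hat p=m(P_Yz+cI)=o(1)m$. Finally,

$$HP_X\hat p=cm\int e^{c(x-Y)/2}\phi'(x-Y)\;e^{c(x-X)/2}\phi'(x-X)\,dx=o(1)m,$$

because the integral pairs two distant translates of one $L^2$ function. So (16) gives

$$\hat Q'\le-\kappa\hat Q+o(1)m^2+r. \tag{23}$$

**The equation for $m$.** Since $\zeta=\varepsilon\chi(v-\gamma w)$,

$$\tilde q=\hat q-\varepsilon m\big(\phi+\chi(v-\gamma w)\big).$$

By (P1), the bracket tends to $v_*-\gamma w_*$ locally around $Y$. This constant is positive by (2). Also $|k'|\le o(\varepsilon)N+r$, by (20) and the lower bound on $H$. Thus (21) becomes

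$$m'=-\varepsilon(\lambda+o(1))m+O(\varepsilon\hat Q^{1/2})+o(1)\|\tilde p\|_*+r,\qquad \lambda=\frac{v_*-\gamma w_*}{cI}\int\phi^*>0.$$

The rate $\varepsilon\lambda$ corresponds to the small eigenvalue in the local stability theory [Jo, Ya, CRS]. Young's inequality gives

$$(m^2)'\le-\varepsilon\lambda m^2+C\varepsilon\hat Q+o(1)\varepsilon^{-1}\|\tilde p\|_*^2+r. \tag{24}$$

Set

$$V=m^2+\delta\varepsilon^{-1}\|\tilde p\|_*^2+A\varepsilon\hat Q.$$

Choose $\delta$ so small that the $m^2$ term coming from (22) is at most $\frac14\varepsilon\lambda m^2$. Choose $A$ so large that (23) absorbs the $\hat Q$ terms coming from (22) and (24). For large $n$ the $o(1)$ terms are absorbed too, and

$$V'\le-\kappa\varepsilon V+\varepsilon^{-1}r.$$

Hence, for each fixed large $n$, both $N$ and $k'$ decay exponentially in $t$.

### 5.4 End of the proof of part (b)

Fix a large $n$. Then $k(t)$ converges exponentially to a limit $1/c_\varepsilon$, where $c_\varepsilon=c_0+o(1)$.

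The function $p=v_x+kv_t$ decays exponentially in $L^2$ near $X(t)$. Its derivative is bounded, so it also decays exponentially at the point $X(t)$. Since $X'=-v_t/v_x$ there, $X(t)-c_\varepsilon t$ converges. By (P2), $Y(t)-c_\varepsilon t$ is bounded.

It follows that the time derivative of $(v,w)(\xi+c_\varepsilon t,t)$ decays exponentially in $L^2_{\rm loc}$. So this function converges locally, with its derivatives, to a profile $\Phi(\xi)$. The function $\Phi(x-c_\varepsilon t)$ solves (1) with constant $\rho$.

By (11), (12) and the bound $S-T\le C/\varepsilon$, the solution is uniformly small at points $x\ge0$ far from $X(t)$. Hence $\Phi(\pm\infty)=0$, and the convergence is uniform on $x\ge0$.

By (P1), Lemma 3 and the proof of (P3), the orbit of $\Phi$ tends to the singular loop of §1.2, traversed once, as $n\to\infty$. So $\Phi$ is a translate of the fast pulse.

The same argument applies on the left half-line. On the bounded interval that remains, $(v,w)\to0$ by (11). This proves the Theorem. ∎

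## 6. Proofs of the corollaries

**Proof of Corollary 1.** By [Zl], there is $\lambda_*>0$ such that the solution of $(N_0)$ with datum $\mathbf 1_{[0,\lambda]}$ tends to $0$ uniformly if $\lambda<\lambda_*$, and to $1$ locally uniformly if $\lambda>\lambda_*$. Compare with the solutions for $\lambda=\lambda_*\pm\delta$ and their translates. This shows that the first family is subthreshold and the second is superthreshold. ∎

On any conducting axon, the mirror image of Lemma 1(a) shows in the same way that the indicators of finite unions of intervals of length at least $2L$ form a superthreshold family. In particular, $\varepsilon_0$ does not depend on the distance between such a stimulus and the heterogeneity.

**Proof of Corollary 2.** Let $F=F_0$. Then $F(1)=(1-2\alpha)/12$ and $F(\alpha)=-\alpha^3(2-\alpha)/12$, so

$$\sigma_*^2=1-F(1)/F(\alpha).$$

Consider any ratio $0<\sigma<\sigma_*$. Suppose that $U\not\equiv1$ is a steady state with $0\le U\le1$ and $U(-\infty)=1$. For $x<0$ we have $U'=-\sqrt{2(F(1)-F(U))}$. Put $\theta=U(0)<1$. Continuity of the flux gives, for $x>0$,

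$$\tfrac12U'^2+F(U)=F(\theta)+\sigma^{-2}\big(F(1)-F(\theta)\big)>\max(0,F(\theta))=\max_{[0,\theta]}F.$$

So $U$ becomes negative, a contradiction. Applying this to both $\sigma$ and $1/\sigma$ shows that $\rho$ is conducting when $1\le\sigma<\sigma_*$. The delay is bounded because $T$ is Lipschitz uniformly in ε.

Now let $\sigma>\sigma_*$. For small $\mu>0$, let $U$ be the steady state of $(N_{-\mu})$ with $U(0)=\alpha$ that decreases to $h_-(-\mu)>0$ as $x\to\infty$. As $\mu\to0$, its first integral on $x<0$ tends to

$$(1-\sigma^2)F(\alpha)>F(1)=\max F.$$

So for small $\mu$, $U$ reaches the a priori bound $M$ at some point $x=-\ell$. Since $|w|\le M\varepsilon t$, the function $U$ is a supersolution of the $v$-equation on $x\ge-\ell$ for $t\le\mu/(M\varepsilon)$. During this time, $v\le U\le\alpha$ on $x\ge0$. ∎
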